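\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\y}{\mathbf y}
\newcommand{\uu}{\mathbf u}
\newcommand{\vv}{\mathbf v}
\newcommand{\cc}{\mathbf c}
\newcommand{\ee}{\mathbf e}
\newcommand{\leg}[2]{\Big(\frac{#1}{#2}\Big)}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\vol}{vol}

\title[The Loughran--Smeets conjecture along hyperplanes]
{On the Loughran--Smeets conjecture for general fibrations
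that are non-split along hyperplanes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the Loughran--Smeets conjecture, with an asymptotic formula, for
every fibration over $\P^n_\Q$ whose non-pseudo-split fibres in codimension
one lie over hyperplanes. The covers that split these fibres may be
non-abelian and branched along arbitrary hypersurfaces.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
In 1990 Serre \cite{Se} bounded the number of conics with a rational point in
a family over $\P^n$, and asked whether his bound is sharp. Loughran--Smeets
\cite{LS} extended both the bound and the question to arbitrary families.

Let $V$ be a smooth projective variety over $\Q$ and let $f:V\to\P^n$ be a
dominant morphism whose generic fibre is geometrically integral. With $H$ the
naive height, put
\[
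N_f(B)=\#\{x\in\P^n(\Q):H(x)\le B,\ f^{-1}(x)(\Q_v)\neq\emptyset
\text{ for all places }v\}.
\]
For a prime divisor $D\subset\P^n$, the absolute Galois group of $\Q(D)$
permutes the geometric components of multiplicity one of the fibre above the
generic point of $D$. Let $\delta_D$ be the proportion of elements that fix
at least one component, and let $\Delta=\sum_D(1-\delta_D)$. It is proved in
\cite{LS} that $N_f(B)\ll B^{n+1}(\log B)^{-\Delta}$. Conjecture 1.6 of that
paper predicts that this is sharp if every $\delta_D$ is positive and some
fibre is everywhere locally soluble. As observed in \cite{LM}, this fibre
should be smooth.

Two cases are known without a hypothesis on the equations of the fibres. One
is $\Delta=0$ \cite[Theorem 1.3]{LS}. The other is due to Loughran--Matthiesen
\cite{LM}, who found the order of magnitude when $n=1$ and every $D$ with
$\delta_D<1$ is a rational point. For $n\ge2$ and $\Delta>0$ the literature
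concerns particular equations or Brauer classes. It includes diagonal conics
\cite{Ho,Gu,LRS}, systems of such conics \cite{CKR}, Fermat curves
\cite{KPSS}, algebraic Brauer classes and multinorm equations \cite{Lo,LM},
and families in many variables \cite{DLS,So}. Park--Sofos \cite{PS} pointed
to the lack of a method for general $f$. They treated all $f$, up to a factor
$(\log B)^{o(1)}$, after allowing $\epsilon\log\log H(x)$ insoluble places.

We allow no insoluble place, and obtain an asymptotic formula under a
condition that involves only the position of the divisors with $\delta_D<1$.

\begin{theorem}\label{main}
Let $n\ge1$ and let $f:V\to\P^n$ be as above. Assume that $\delta_D>0$ for
all prime divisors $D\subset\P^n_\Q$, and that every $D$ with $\delta_D<1$ is
a hyperplane. Then, as $B\to\infty$,
\[
N_f(B)=(c_f+o(1))\frac{B^{n+1}}{(\log B)^{\Delta}},
\]
where $c_f$ is given by \eqref{constant}. If $f$ is smooth along an everywhere
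locally soluble fibre above a rational point, then $c_f>0$. In particular,
the Loughran--Smeets conjecture holds for $f$.
\end{theorem}

There may be any number of hyperplanes, and they may meet in any way. For an
example take $n\ge2$, $m\ge3$, pairwise independent linear forms
$L_1,\dots,L_d$, and a smooth model of the family of plane curves
\[
\Phi(x;X,Y)=L_1(x)\cdots L_d(x)Z^m,
\]
where $\Phi$ is a general form of degree $d$ in $x$ and degree $m$ in $X,Y$.
Above $L_i=0$ there are $m$ lines. They are permuted by an $S_m$-cover of the
hyperplane, branched along a hypersurface of degree $2d(m-1)$. The theorem
applies with $\Delta=d\sum_{k=0}^m(-1)^k/k!$.

\subsection{Connection to additive combinatorics}
Solubility at a prime $p\mid L_i(x)$ depends on the Frobenius class of the
point $x\bmod p$ in a cover of the hyperplane $L_i=0$. For a constant cover
the class depends only on $p$. One then has a linear correlation of
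multiplicative functions, which is the setting of \cite{LM}. In general the
condition involves all of $x$ modulo $L_i(x)$, and the combined modulus has
size $B^d$. This is one of the two obstacles described in
\cite[\S1.5]{LM}.

Our main idea is to write the coordinates of $x$ as the maximal minors of an
$n\times(n+1)$ matrix. Adding the coefficient vector of $L_i$ to a row changes
neither $L_i(x)$ nor the projective class of $x$ modulo $L_i(x)$. These $d$
operations commute, so the Cauchy--Schwarz inequality removes all $d$
conditions together. We do this in the lattice $p\mid L_1(x)$, for a single
prime $p$, and keep the condition at $p$. What remains is a complete sum over
$\F_p^n$. A monodromy computation shows that it cancels, except for abelian
characters ramified only where the hyperplanes meet (Lemma \ref{A}).

Those characters give power residue symbols between the numbers $L_i(x)$.
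A second differencing argument (Lemmas \ref{D}--\ref{C}) shows that they also
cancel, unless their product is constant by quadratic reciprocity. The
surviving terms produce the sum over $b$ in \eqref{constant}.

\begin{remark}
We use the inverse theorem of Leng--Sah--Sawhney \cite{LSS} and Leng's
equidistribution theorem \cite{Le}, through Lemma \ref{typeII}. The proof of
that lemma follows the type II arguments of Green--Tao \cite{GT} and Leng
\cite{Le}; see also \cite{MTW}. Our treatment of exceptional zeros is modelled
on that of Tao--Ter\"av\"ainen \cite{TT}.
\end{remark}

\begin{remark}
The constant \eqref{constant} is built from Gamma factors, local volumes and
Brauer symbols, as anticipated by Loughran--Rome--Sofos \cite{LRS}. The proof
uses the linearity of the $L_i$ throughout. It does not treat divisors of
higher degree with $\delta_D<1$.
\end{remark}

\section{Prerequisites}
We assume that $B$ is large, and write
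\[
\LL=\log B,\quad \ell=\log\log B,\quad y_1=e^{\ell^4},\quad
y_2=e^{\ell^{C_0}},\quad Q=e^{\LL^{1/100}},\quad z=e^{\LL^{1/10}}.
\]
The constant $C_0\ge20$ is chosen in Lemma \ref{B}. Put
$\Pi=\prod_{p\le z}(1-1/p)$ and $[H]=\Z\cap[1,H]$. We denote averages by $\E$
and complex conjugation by $\mathcal C$. Implied constants may depend on $f$,
and $w_0$ is a sufficiently large constant depending on $f$.

\subsection{Geometric prerequisites}
We identify subvarieties of $\P^n$ with their affine cones. Let
$D_i=\{L_i=0\}$, for $1\le i\le d$, be distinct hyperplanes that include all
$D$ with $\delta_D<1$. We take $d\ge2$ and the $L_i$ primitive integral, and
write $\delta_i=\delta_{D_i}$. A \emph{flat} is a subspace $D_i\cap D_j$ with
$i\ne j$. For each flat $E\subset D_i$ fix an index $j(i,E)\neq i$ with
$E\subset D_{j(i,E)}$.

Choose a finite Galois extension of $\Q(D_i)$ that splits the components of
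the fibre and contains $\sqrt{L_j/L_k}$ for all $j,k\ne i$. Let $G_i$ be its
group and $G_i^0$ its geometric subgroup. Let $C_i\subset G_i$ be the set of
elements that fix a component of multiplicity one, so that
$|C_i|=\delta_i|G_i|$. The one-dimensional characters of $G_i/G_i^0$ form a
set $\Xi_i$ of primitive Dirichlet characters. A product $R$ of an even number
of the forms $L_j$, $j\neq i$, defines a character $\chi_R:G_i\to\{\pm1\}$.

The extension gives an \'etale cover of a dense open set
$U_i\subset D_i\setminus\bigcup_{j\ne i}D_j$, which we spread out over the
primes $p>w_0$. For $x\in U_i(\F_p)$ put $\theta_{i,p}(x)=1$ if the Frobenius
class of $x$ lies in $C_i$, and $\theta_{i,p}(x)=0$ otherwise. Let
$\gamma_{i,R}(p)$ be the mean of $1_{C_i}\chi_R$ on a coset of $G_i^0$ that
represents Frobenius at $p$. Then $|\gamma_{i,R}(p)|\le\gamma_{i,1}(p)\le1$,
and $\gamma_{i,1}(p)$ has mean $\delta_i$ over the primes.

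\begin{lemma}\label{local}
There is a closed cone $Z\subset\mathbb A^{n+1}$ of codimension at least two,
containing every $D_i\setminus U_i$, with the following property. Let $p>w_0$
and $x\in\Z_p^{n+1}$ satisfy
\begin{equation}\label{transversal}
x\bmod p\notin Z,\qquad p^2\nmid L_i(x)\quad(1\le i\le d).
\end{equation}
Then $f^{-1}(x)(\Q_p)\ne\emptyset$ if and only if $\theta_{i,p}(x)=1$
whenever $p\mid L_i(x)$.
\end{lemma}
\begin{proof}
Spread out and remove a closed set of codimension two. Then the smooth locus
of the fibre above $x\bmod p$ is geometrically integral, unless $x\bmod p$
lies on one of finitely many divisors $D$. In that case Frobenius permutes its
geometric components through the cover attached to $D$. Some component is
fixed, except when $D=D_i$ and $\theta_{i,p}(x)=0$. A fixed component yields a
$\Q_p$-point by Lang--Weil and Hensel's lemma. In the excepted case the fibre
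modulo $p$ is non-split and $x$ meets $D_i$ transversally, so there is no
$\Q_p$-point by \cite[Theorem 2.8]{LS}.
\end{proof}

Let $\Omega_\infty$ be the set of non-zero $x\in[-1,1]^{n+1}$ whose fibre has
a real point. Let $\Omega_p$ be the set of primitive $x\in\Z_p^{n+1}$ whose
fibre has a $\Q_p$-point, and let $\Omega_p^\circ$ be the subset where
\eqref{transversal} holds. Chebotarev's theorem over $\F_p$ gives
\begin{equation}\label{volume}
\vol\Omega_p^\circ=1-\sum_i\frac{1-\gamma_{i,1}(p)}p+O(p^{-3/2}),\qquad
\vol(\Omega_p\setminus\Omega_p^\circ)\ll p^{-2}.
\end{equation}

\begin{definition}\label{defB}
A \emph{pattern} is a set of pairs $(i,E)$, with $E\subset D_i$ a flat, in
which each $i$ and each $E$ occurs an even number of times. Given a pattern,
match in pairs the indices attached to each flat. This gives a graph $\ee$ on
$\{1,\dots,d\}$ with even degrees. Fix one such graph for each pattern, and
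call the resulting set $\mathcal G$. For $\ee\in\mathcal G$ put
$R_i=\prod_{\{i,j\}\in\ee}L_j$.

For $b=(\ee,\xi_1,\dots,\xi_d)$ with $\ee\in\mathcal G$ and $\xi_i\in\Xi_i$,
and for a place $v$, put
\[
b_v(x)=\prod_i\xi_{i,v}(L_i(x))\prod_{\{i,j\}\in\ee}(L_i(x),L_j(x))_v .
\]
Here $(\cdot,\cdot)_v$ is the Hilbert symbol, and $\prod_v\xi_v$ is the
id\`ele class character with $\xi_p(p)=\xi(p)$ at unramified $p$. Let
$\mathcal B$ be the finite set of those $b$ such that $\xi_i\chi_{R_i}=1$ on
$C_i$ for every $i$. Define
\begin{equation}\label{constant}
c_f=\frac1{2\prod_i\Gamma(\delta_i)}\sum_{b\in\mathcal B}
\int_{\Omega_\infty}b_\infty(x)\,dx\
\prod_p\Big(1-\frac1p\Big)^{-\Delta}\int_{\Omega_p}b_p(x)\,dx .
\end{equation}
\end{definition}
We have $\prod_vb_v(x)=1$ for rational $x$ outside the $D_i$. If
$b\in\mathcal B$ and $p>w_0$, then $b_p=1$ on $\Omega_p^\circ$. So the
products in \eqref{constant} converge, by \eqref{volume}.

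Let $N_i$ be the subgroup of $G_i^0$ generated by its commutators and by the
inertia groups of all geometric prime divisors of $D_i$ that are not flats. It
is normal in $G_i$. Subtract from $1_{C_i}$ its mean on each coset of $N_i$.
Evaluating this class function at Frobenius gives a function
$\theta_{i,p}^\perp:U_i(\F_p)\to[-1,1]$, which we extend by zero to
$D_i(\F_p)$. A \emph{Kummer function} on $D_i(\F_p)$ is a function
\begin{equation}\label{kummer}
x\longmapsto\prod_{E\subset D_i}\chi_{i,E,p}\big(L_{j(i,E)}(x)\big),
\end{equation}
where the $\chi_{i,E,p}$ are Dirichlet characters modulo $p$, of order
dividing $|G_i^0|$, whose product is principal.

\begin{lemma}\label{expand}
On $U_i(\F_p)$, the function $\theta_{i,p}-\theta_{i,p}^\perp$ is a
combination of at most $|G_i^0|$ Kummer functions, with coefficients of modulus
at most $1$. The terms in which all characters are real are
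$\gamma_{i,R}(p)(\frac{R(x)}p)$, one for each set of flats in $D_i$ of even
cardinality. Here $R$ is any product of forms $L_j$ that cuts out this set on
$D_i$.
\end{lemma}
\begin{proof}
Let $\sigma G_i^0$ be the Frobenius coset. Our function comes from a function
on $\sigma G_i^0/N_i$ that is invariant under conjugation by $G_i^0$. Its
Fourier expansion therefore involves only $\sigma$-invariant characters of the
abelian group $G_i^0/N_i$. Each of these extends to a character of
$\langle\sigma\rangle G_i^0$. It is geometrically unramified outside the
flats, so geometrically it is the Kummer character of a monomial of degree
zero in the $L_{j(i,E)}$. Invariance under $\sigma$ forces its geometric order
to divide $p-1$. Its values at Frobenius elements are thus a constant multiple
of \eqref{kummer}. The real characters of $G_i^0/N_i$ are the restrictions of
the $\chi_R$, and the coefficient of $\chi_R$ is $\gamma_{i,R}(p)$.
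\end{proof}

For the next lemma let $n\ge2$ and choose integral coordinates with $L_1=x_0$.
Regard $\theta_{1,p}^\perp$ as a function of $\y=(x_1,\dots,x_n)$, and put
$L_j'(\y)=L_j(0,\y)$. For $\uu\in\mathbb A^n$, $h\in\mathbb A^d$ and
$\omega\in\{0,1\}^d$ define
\begin{equation}\label{cube}
\y_\omega=\y+\omega_1h_1\uu+
\sum_{j\ge2}\omega_jh_j\big(L_j'(\uu)\y-L_j'(\y)\uu\big).
\end{equation}

\begin{lemma}\label{monodromy}
There is a non-zero integer polynomial $\mathcal D(\uu,h)$ such that
\[
\sum_{\y\in\F_p^n}\prod_\omega\theta^\perp_{1,p}(\y_\omega)\ll p^{n-1/2}
\]
for all $p>w_0$ and all $(\uu,h)$ over $\F_p$ with $\mathcal D(\uu,h)\neq0$.
\end{lemma}
\begin{proof}
Pull back the cover of $U_1$ along each of the maps $\y\mapsto\y_\omega$. Let
$\mathcal M\subset\prod_\omega G_1^0$ be the geometric monodromy group of the
resulting cover. We claim that for general complex $(\uu,h)$ it contains
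$N_1\times1\times\dots\times1$, where $N_1$ sits in the coordinate $\omega=0$.
This property is constructible. It therefore holds in every fibre outside a
hypersurface $\mathcal D=0$ over $\Z$. The lemma then follows from
Chebotarev's theorem over $\F_p$, which is uniform in algebraic families,
because the class function defining $\theta^\perp_{1,p}$ has mean zero on each
coset of $N_1$.

To prove the claim we may restrict to a plane $\y=s\uu+t\vv$, with
$(\uu,\vv,h)$ general. Use $s/t$ as a coordinate on the associated projective
line. By Bertini's theorem the cover has geometric group $G_1^0$ on this line.
So $G_1^0$ is generated by inertia elements $\sigma_\beta$, one for each point
$\beta$ of the line outside $U_1$. All these points are finite, and every
inertia group in $G_1^0$ is conjugate to some $\langle\sigma_\beta\rangle$.
Let $\beta_j$ be the zero of $L_j'$, and put
$J_\beta=\{j\ge2:\beta_j=\beta\}$.

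The point $\y_\omega$ has coordinate $\beta'$ along the affine line
\[
s+\omega_1h_1=t\Big(\beta'+\sum_{j\ge2}\omega_jh_jL_j'(\uu)(\beta'-\beta_j)\Big).
\]
For general $h$, this is the line $s=\beta t$ only if $\beta'=\beta$ and
$\omega$ is supported on $J_\beta$. A loop around $s=\beta t$ therefore gives
an element $g_\beta\in\mathcal M$ that is trivial at all other $\omega$. Since
$\mathcal M$ surjects onto the coordinate $\omega=0$, we may conjugate
$g_\beta$ so that this coordinate is $\sigma_\beta$.

If $J_\beta$ is empty, then $g_\beta$ is supported at $\omega=0$. If
$\beta\ne\beta'$, then $J_\beta\cap J_{\beta'}=\emptyset$, so
$[g_\beta,g_{\beta'}]$ is supported at $\omega=0$. Hence the normal subgroup
$\{g\in G_1^0:(g,1,\dots,1)\in\mathcal M\}$ contains all commutators and the
inertia of every divisor that is not a flat. It contains $N_1$, as claimed.
\end{proof}

\subsection{Analytic prerequisites}
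We use the fundamental lemma of sieve theory \cite[Chapter 6]{FI} as follows.
Take the integer vectors in a cube of side at least $B^{1/2}$ that lie in a
class modulo $q\le B^{1/10}$. For primes $w_0<p\le B^{1/100}$ with $p\nmid q$,
remove a set of classes modulo $p^2$ of density $g_p\le1/2$, with
$g_p\ll1/p$. The surviving proportion is $O(\prod_p(1-g_p))$. If only primes
$p\le z$ are used, it is $(1+O(e^{-\sqrt\LL}))\prod_p(1-g_p)$.

In particular, fix a cube $\mathcal K$ and let $q\le\LL^{O(1)}$. By Lemma
\ref{local} and \eqref{volume},
\begin{equation}\label{upper}
\#\{x\in B\mathcal K:x\equiv a\bmod q,\ x\in\Omega_p\text{ for all }p\nmid q\}
\ll\frac{\vol\mathcal K}{q^{n+1}}\Big(\frac q{\varphi(q)}\Big)^d
\frac{B^{n+1}}{\LL^\Delta}.
\end{equation}

\begin{lemma}\label{ekedahl}
Fix $w$ and a closed subscheme $\mathcal Z\subset\mathbb A^k_\Z$ whose generic
fibre has codimension at least two. Let $\mathfrak z(x)$ be the indicator of
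the condition that $x\bmod p\notin\mathcal Z$ for all $p>w$. Let $x$ range over
a box $\prod_j[-X_j,X_j]$ with $4\le Y^2\le X_j\le B^{O(1)}$. Then the
proportion of $x$ that lie in $\mathcal Z$ modulo some prime $p>Y$ is
$O(\LL/Y)$. Moreover,
\[
\E_x\Big|\mathfrak z(x)-\sum_{\substack{e\le Y\\p\mid e\Rightarrow p>w}}
\mu(e)1_{x\bmod e\in\mathcal Z}\Big|\ll\LL Y^{-1/4}.
\]
\end{lemma}
\begin{proof}
The first assertion follows from \cite[Lemma 2.1]{BHB}. For square-free
$e\le Y^2$, the condition $x\bmod e\in\mathcal Z$ has probability
$O(e^{-7/4})$. The difference in the second assertion vanishes unless this
condition holds for a prime $e>Y$ or for a square-free $e\in(Y,Y^2]$. That has
probability $O(\LL Y^{-1/2})$. The mean square of the difference is
$O(\sum_{e,e'}[e,e']^{-7/4})=O(1)$. Now apply Cauchy--Schwarz.
\end{proof}

The next lemma combines the prime ideal theorem with the theorems of
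Landau--Page and Siegel; see \cite[Chapter 5]{IK} and \cite{Fo,We}.

\begin{lemma}\label{pnt}
Fix a number field $k$ and let $Y\ge3$. With at most one exception, every
primitive ray class character $\psi$ of $k$ whose conductor has norm at most
$Y$ satisfies
\[
\sum_{\mathrm N\mathfrak p\le X}\psi(\mathfrak p)\log\mathrm N\mathfrak p
=1_{\psi=1}X+O(Xe^{-c\sqrt{\log X}})\qquad(\log X\ge(\log Y)^2),
\]
where $c=c(k)>0$. The exceptional character is quadratic, and its conductor
has norm $\gg_A(\log Y)^A$ for every $A$. For it the formula holds with an
extra term $-X^\beta/\beta$, where $1/2<\beta<1$.
\end{lemma}

\begin{lemma}\label{model}
Fix $i$ and $R$. Let $\gamma$ be the completely multiplicative function with
$\gamma(p)=\gamma_{i,R}(p)$ for $p>z$ and $\gamma(p)=0$ for $p\le z$. There
are a set $\Xi^*$ of $O(1)$ primitive Dirichlet characters, and functions
$\rho_\chi\ll1$ on $[B^{3/4},B^2]$, with the following properties.
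\begin{enumerate}
\item Each $\chi\in\Xi^*$ has order $O(1)$. Its conductor $q^*$ satisfies
$\LL^A\ll_Aq^*\le Q$ for every $A$.
\item We have $\rho_\chi(u')-\rho_\chi(u)\ll|u'/u-1|+B^{-1/2}$.
\item Let $\gamma^*(r)=\Pi^{-1}\sum_{\chi\in\Xi_i\cup\Xi^*}
\overline\chi(r)\rho_\chi(r)$ if $r$ has no prime factor $p\le z$, and
$\gamma^*(r)=0$ otherwise. Then the sum of $\gamma-\gamma^*$ over any
progression of modulus at most $Q$ in $[X,2X]\subset[B^{3/4},B^2]$ is
$O(X/Q)$.
\item For $\xi\in\Xi_i$ and $u=B^{1+o(1)}$ we have
$\rho_\xi(u)=(\epsilon+o(1))\Pi^{\delta_i}\LL^{\delta_i-1}/\Gamma(\delta_i)$.
Here $\epsilon=1$ if $\xi\chi_R=1$ on $C_i$, and $\epsilon=0$ otherwise.
\end{enumerate}
\end{lemma}
\begin{proof}
By Artin induction, $\gamma_{i,R}(p)$ is a fixed linear combination of sums
$\sum_{\mathrm N\mathfrak p=p}\psi(\mathfrak p)$, with $\psi$ ray class
characters of fixed number fields. Let $\chi$ be primitive of conductor at
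most $Q$, and apply Lemma \ref{pnt} to $\psi\cdot(\chi\circ\mathrm N)$. For
$X\ge z$ we obtain
\[
\sum_{z<p\le X}\gamma(p)\chi(p)\log p=\int_z^X\kappa_\chi(u)\,du+O(XQ^{-3}).
\]
For $\chi=\xi\in\Xi_i$, the function $\kappa_\xi$ is the constant
$|G_i|^{-1}\sum_{g\in C_i}\xi(g)\chi_R(g)$. Let $\Xi^*$ consist of the $\chi$
for which some $\psi\cdot(\chi\circ\mathrm N)$ is exceptional. These satisfy
(1), and for them $\kappa_\chi$ is a bounded combination of powers
$u^{\beta-1}$. For all other $\chi$ we have $\kappa_\chi=0$. Put
\[
\rho_\chi(u)=\frac1{\log u}\sum_{r\le u/z}
\frac{\gamma(r)\chi(r)}r\,\kappa_\chi(u/r).
\]
This is bounded and satisfies (2). The identity
$\gamma\log=\gamma*(\gamma\Lambda)$ and partial summation give
$\sum_{r\in I}\gamma(r)\chi(r)=\int_I\rho_\chi+O(X/Q)$ for intervals
$I\subset[X,2X]$. The same formula holds for $\gamma^*$, by the fundamental
lemma on intervals of length $X/Q^2$. Orthogonality of characters gives (3).

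For fixed $s>0$, Chebotarev's theorem gives
\[
\sum_r\gamma(r)\xi(r)r^{-1-s/\LL}=(1+o(1))(\Pi\LL/s)^{\kappa_\xi}.
\]
If $\epsilon=1$, then $\kappa_\xi=\delta_i$ and $\gamma\xi$ is the
non-negative function $\gamma^0$ attached to $R=1$. The continuity theorem for
Laplace transforms gives
$\sum_{r\le u/z}\gamma^0(r)/r\sim(\Pi\LL)^{\delta_i}/\Gamma(1+\delta_i)$,
which proves (4) in this case. If $\epsilon=0$, then $\Re\kappa_\xi<\delta_i$.
Since $\Pi\LL\to\infty$, the same asymptotic then holds for the non-negative
functions $\gamma^0+\Re(\gamma\xi)$ and $\gamma^0+\Im(\gamma\xi)$. Subtracting
the one for $\gamma^0$ proves (4).
\end{proof}

\subsection{Combinatorial prerequisites}
We write $\|\cdot\|_{U^J[X]}$ for the normalised Gowers norm on $[X]$.

\begin{lemma}\label{cs}
Let $\Theta$ be a finitely supported function on $\Z^k$. Let $F,g_1,\dots,g_J$
be bounded by $1$, with $g_j$ invariant under translation by $v_j\in\Z^k$. Put
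\[
\|F\|_x^{2^J}=\E_{h^0,h^1\in[H]^J}\prod_{\omega\in\{0,1\}^J}
\mathcal C^{|\omega|}F\Big(x+\sum_jh_j^{\omega_j}v_j\Big)\ge0.
\]
Then
\[
\Big|\sum_x\Theta(x)F(x)\prod_jg_j(x)\Big|\le\sum_x|\Theta(x)|\,\|F\|_x
+\max_{h\in[H]^J}\sum_x|\Theta(x+h\cdot v)-\Theta(x)|.
\]
Suppose also that $J\ge2$ and $F=g\circ\lambda$, where $g$ is supported on
$[X]$. Here $\lambda$ is a linear form that takes integer values $O(X)$ on the
support of $\Theta$, and the $\lambda(v_j)$ are non-zero integers of size
$O(X/H)$. Then $\|F\|_x$ may be replaced by $O((X/H)^J\|g\|_{U^J[X]})$.
\end{lemma}
\begin{proof}
Replace $x$ by $x+h\cdot v$ and average over $h\in[H]^J$. As
$g_j(x+h\cdot v)$ does not depend on $h_j$, the first bound follows from $J$
applications of Cauchy--Schwarz. For the second, let $h$ run over
$(\Z/N\Z)^J$, where $N\asymp X$ is a prime large enough to prevent
wrap-around. Absorb the conditions $h_j\in[H]$ into the factors that are
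independent of some other coordinate. The same argument gives the $U^J$ norm on
$\Z/N\Z$, since the $\lambda(v_j)$ are invertible modulo $N$.
\end{proof}

\begin{lemma}\label{typeII}
Let $J\ge2$ and $0<\eta<1/10$. Let $\alpha$ and $\beta$ be supported on
$[M,4M]$ and $[N,4N]$, and put $X=16MN$. Assume that $\alpha$, $\beta$ and
$\alpha*\beta$ are bounded by $1/\eta$, and that
$\|\alpha*\beta\|_{U^J[X]}\ge\eta$. Then for some
$K\le\exp((\log1/\eta)^{O_J(1)})$, either $\min(M,N)\le K$, or
$|\sum_{t\in P}(\alpha*\beta)(t)|\ge X/K$ for a progression $P$ of modulus at
most $K$.
\end{lemma}
\begin{proof}
Call a number \emph{tame} if it is at most $\exp((\log1/\eta)^{O_J(1)})$, and
\emph{large} if the reciprocal of its modulus is tame. Call a nilsequence
$F(g(\cdot)\Gamma)$ on $G/\Gamma$ tame if it has degree $O_J(1)$, dimension
$(\log1/\eta)^{O_J(1)}$, and tame complexity and Lipschitz norm. We use three
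results.

(a) By \cite{LSS}, our hypotheses imply that $\alpha*\beta$ has large
correlation on $[X]$ with a tame nilsequence.

(b) Let $G$ have step $s$, and let $F$ have a non-zero frequency $\xi$ of tame
size on the last term $G_{(s)}$ of the lower central series. Suppose that the
tame nilsequence $F(g(\cdot)\Gamma)$ has large mean on a box in $\Z^4$. By the
main theorem of \cite{Le}, either a side of the box is tame, or there are
horizontal characters $\psi_k$ of tame size with two properties. The
smoothness norms of the $\psi_k\circ g$ are tame, and $\xi$ kills the
commutators of any $s$ elements of $\bigcap_k\ker\psi_k$.

(c) Suppose that $g$ is a sequence on $[X]$, that the $\psi_k$ have tame size,
and that the $\psi_k\circ g$ have tame smoothness norms. By
\cite[Appendix A]{Le} we have $g=\varepsilon g'\pi$, where $g'$ takes values
in $\bigcap_k\ker\psi_k$, $\varepsilon$ is smooth, and $\pi$ is rational and
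periodic modulo $\Gamma$, all with tame parameters.

Assume that $M$ and $N$ exceed the tame quantities below. Suppose that
$(\alpha*\beta)1_P$ has large correlation with a tame nilsequence of step
$s\ge1$, for a progression $P$. Its modulus $q$ is then tame. We show that the
same holds with step $s-1$ and another progression. In view of (a), this proves
the lemma.

By vertical Fourier expansion we may assume that $F$ has a frequency $\xi$ of
tame size on $G_{(s)}$. If $\xi=0$, pass to $G/G_{(s)}$. Otherwise split the
supports of $\alpha$ and $\beta$ into progressions $m=m_0+q\mu$ and
$r=r_0+q\nu$, shorter by a tame factor. We can do so in such a way that the
pairs of progressions on which $1_P(mr)$ is not constant contribute
negligibly. Choose one of the other pairs and apply Cauchy--Schwarz twice. Then
\[
F(g(mr)\Gamma)\overline{F(g(mr')\Gamma)}\,
\overline{F(g(m'r)\Gamma)}F(g(m'r')\Gamma)
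\]
has large mean in $(\mu,\nu,\mu',\nu')$. Apply (b) on $G^4$, and write
$\psi_k=(\psi_{k,1},\dots,\psi_{k,4})$.

Let $\psi_{k,1}(g(t))=\sum_la_lt^l$. For $j\ge1$ the monomial $\mu^j\nu^j$
arises only from $\psi_{k,1}$, and its coefficient is
$q^{2j}\sum_{l\ge j}\binom lj^2(m_0r_0)^{l-j}a_l$. Downward induction on $j$
gives a tame positive integer $q'$ such that all $X^j\|q'a_j\|_{\R/\Z}$ are
tame. The other three components are treated alike. So (c) applies to tame
multiples of the $\psi_{k,j}$, whose common kernel we call $G'$. Since
$G'\times1\times1\times1\subset\bigcap_k\ker\psi_k$, the frequency $\xi$ kills
$G'_{(s)}$. Pass to a subprogression on which $\pi\Gamma$ is constant and
$\varepsilon$ is nearly constant. There our nilsequence is approximated by a
tame nilsequence on $G'/G'_{(s)}$, as required.
\end{proof}

\section{Removing the geometric monodromy}
Fix $w\ge w_0$ and an integer $W$ whose prime factors are the primes $p\le w$.
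A primitive class $a\bmod W$ with $\prod_iL_i(a)\ne0$ is called \emph{fine} if
the following holds for all $x$ in the class, all $i$ and all $p\le w$: the
ratio $L_i(x)/L_i(a)$ is a square in $\Z_p^\times$ and is killed by $\xi_p$
for every $\xi\in\Xi_i$. Fix a fine class. Fix also a Lipschitz function
$\Upsilon:\R^{n+1}\to[0,1]$ with compact support in one connected component of
$\{L_1\cdots L_d\neq0\}$. Implied constants may now depend on these data. We
shall estimate
\[
T(B)=\sum_{\substack{x\equiv a\bmod W\\
x\in\Omega_p^\circ\text{ for all }p>w}}\Upsilon(x/B).
\]

Let $m_i=m_i(x)$ be the largest divisor of $L_i(x)$ that is coprime to $W$. In
our range it is a fixed rational multiple of $L_i(x)$, and $m_i\asymp B$. Call
a positive integer \emph{admissible} if it is square-free, is coprime to $W$,
has at most $\ell^2$ prime factors, and has a prime factor in each of the four
intervals
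\[
(e^{\ell^7},e^{\ell^8}],\qquad
(e^{\LL^{j/100}},e^{\LL^{(j+1)/100}}]\quad(j=1,2,3).
\]
If $m_i$ has no prime factor in one of these intervals, the sieve bound
\eqref{upper} improves by a factor $O(\ell^{-\delta_i})$. The proportion of
$x$ for which $m_i$ has more than $\ell^2$ prime factors is
$O(2^{-\ell^2}\LL)$. Let $\mathfrak z$ be the function of Lemma \ref{ekedahl}
attached to $Z$. Then Lemma \ref{local} gives
\begin{equation}\label{start}
T(B)=\sum_{x\equiv a\bmod W}\Upsilon(x/B)\mathfrak z(x)
\prod_i1_{\rm adm}(m_i)\prod_{p\mid m_i}\theta_{i,p}(x)
+o(B^{n+1}\LL^{-\Delta}).
\end{equation}

Expanding the $\theta_{i,p}$ will lead to sums
\begin{equation}\label{S}
S=\sum_{x\in\mathcal X}\Upsilon(x/B)\prod_ia_i(m_i)
\prod_{p\mid m_i}\phi_{i,p}(x).
\end{equation}
Here $\mathcal X$ is a class of modulus at most $e^{\ell^3}$ inside
$a\bmod W$. Each $a_i$ is bounded by $1$ and supported on a set $\mathcal S_i$
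of admissible integers. Each $\phi_{i,p}$ is a function on $D_i(\F_p)$ that is
bounded by $1$, invariant under scalars and zero on the flats. In Lemmas
\ref{A}--\ref{C} we assume $n\ge2$.

\begin{lemma}\label{A}
Suppose that every $m\in\mathcal S_1$ has a prime factor $p>y_1$ with
$\phi_{1,p}=\theta^\perp_{1,p}$. Then $S\ll e^{-\ell^3}B^{n+1}$.
\end{lemma}
\begin{proof}
Assign one such prime to each element of $\mathcal S_1$, and write
$S=\sum_pS_p$ accordingly. Put $\tau=e^{2\ell^3}$. It suffices to show that
$S_p\ll B^{n+1}/(\tau p)$. Choose coordinates with $L_1=x_0$, and assume that
$x_0>0$ on the support of $\Upsilon$. Write
\[
x=(pm,\y),\qquad X=(B/p)^{1/n}.
\]
Then $m\asymp X^n$, and admissibility gives $X^n\gg Q$. Only primitive $x$
contribute, so $(m,\y)$ is primitive.

\emph{Passing to matrices.} To an integer matrix $A=(-\cc\mid M)$, with $M$ of
size $n\times n$, attach
\[
m(A)=\det M,\qquad \y(A)=\adj(M)\cc,\qquad x(A)=(pm(A),\y(A)).
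\]
The rows of $A$ annihilate $(m(A),\y(A))$. A primitive $(m,\y)$ with $m>0$
comes from $A$ exactly when $\cc=M\y/m$ and the rows of $M$ form an oriented
basis of the lattice $\{k\in\Z^n:k\cdot\y\equiv0\bmod m\}$, which has index
$m$. These matrices form one free $\mathrm{SL}_n(\Z)$-orbit.

The number of $(m,\y)$ in our range for which this lattice has a non-zero
vector of length at most $X/\tau$ is
\[
\ll B^n\sum_{0<|k|\le X/\tau}\ \sum_{m\asymp X^n}\frac{\gcd(k,m)}m
\ll B^n(X/\tau)^n=\frac{B^{n+1}}{\tau^np}.
\]
In all other cases Minkowski's theorem gives a basis with $\|M\|\le\tau^nX$.
Let $\varrho(M)$ be the piecewise linear function of $\|M\|$ that is $1$ up to
$\tau^nX$ and $0$ beyond $2\tau^nX$. Define
\[
\Theta(A)=\frac{\Upsilon(x(A)/B)\,\varrho(M)}
{\max\{1,\sum_{g\in\mathrm{SL}_n(\Z)}\varrho(gM)\}}.
\]
The sum of $\Theta$ over an orbit is at most $\Upsilon(x/B)$, with equality
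outside the exceptional set. On the support of $\Theta$ we have
$\det M\asymp X^n$, so only matrices $g$ with $\|g\|\le\tau^{O(1)}$ occur.
Hence, as a function of $(M/X,\cc/(pX))$, the weight $\Theta$ has Lipschitz
constant $\tau^{O(1)}$ and is supported in a ball of radius $\tau^{O(1)}$.
Note that $X^{n^2}(pX)^n=B^{n+1}/p$.

\emph{The invariant directions.} Put $\lambda_1=(1,0,\dots,0)$. For $j\ge2$
let $\lambda_j$ be the integer vector with $\lambda_j\cdot(m,\y)=L_j(x)$. Let
$v_j$ be the matrix whose last row is $\lambda_j$ and whose other rows vanish.
The number $\lambda_j\cdot(m(A),\y(A))$ is the determinant of $A$ with the row
$\lambda_j$ adjoined. So it is invariant under $A\mapsto A+v_j$.

Let $p'$ be a prime dividing this number. Suppose that $A$ and $A+hv_j$ both
give primitive vectors. Modulo $p'$, both vectors are annihilated by the rows
of $A$, and these rows are independent. So the two vectors are proportional
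modulo $p'$. It follows that the $j$-th factor of \eqref{S}, with
$\phi_{1,p}$ omitted when $j=1$, agrees on the matrices that occur with a
$v_j$-invariant function $g_j$ bounded by $1$. Thus
\[
S_p=\sum_{\substack{(m(A),\y(A))\text{ primitive}\\x(A)\in\mathcal X}}
\Theta(A)\,\theta^\perp_{1,p}(\y(A))\prod_{j=1}^dg_j(A)
+O\Big(\frac{B^{n+1}}{\tau p}\Big).
\]
Matrices of rank less than $n$ have codimension two. By Lemma \ref{ekedahl} we
may replace the two conditions of summation, with the same error, by a signed
sum of $\tau^{O(1)}$ residue classes. Their moduli satisfy
$q\le\tau^{O(1)}<p$.

\emph{The complete sum.} On each class apply Lemma \ref{cs}, with the vectors
$qv_j$ and $H=\exp(\ell^{7/2})$. The shifts move $(M/X,\cc/(pX))$ by
$O(qH/X)$, so the last term in that lemma is acceptable. Next apply H\"older's
inequality. By positivity, enlarge the range of $M$ to a cube, and that of
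$\cc$ to a cube whose side is a multiple of $p$. We are left with
\[
\tau^{O(1)}\frac{B^{n+1}}p\Big(\E_{M,h^0,h^1}\,\E_{\cc\bmod p}\prod_\omega
\theta^\perp_{1,p}\Big(\y\big(A+q\textstyle\sum_jh_j^{\omega_j}v_j\big)\Big)
\Big)^{1/2^d}.
\]
Modulo $p$ we have $\lambda_j=(0,L_j')$ for $j\ge2$. Suppose that
$m=\det M\not\equiv0$, and put $\uu=\adj(M)(0,\dots,0,1)^t$ and $\y=\y(A)$.
Linearity in the last row gives
\[
\y\Big(A+\sum_jh_jv_j\Big)\equiv\y-h_1\uu+
\sum_{j\ge2}\frac{h_j}m\big(L_j'(\uu)\y-L_j'(\y)\uu\big)\pmod p.
\]
This has the form \eqref{cube}, and $\y$ runs over $\F_p^n$ as $\cc$ does. The
map $(M,h)\mapsto(\uu,-h_1,h_2/m,\dots,h_d/m)$ is dominant. So Lemma
\ref{monodromy} bounds the average over $\cc$ by $O(p^{-1/2})$, unless a fixed
non-zero polynomial in $(M,qh^0,qh^1)$ vanishes modulo $p$. By the
Schwartz--Zippel lemma this has probability $O(1/H)$. Since $H$ and $p$ exceed
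every fixed power of $\tau$, the lemma follows.
\end{proof}

It remains to treat Kummer functions. We shall \emph{freeze the primes up to}
$y$, where $y\in\{y_1,y_2\}$. This means fixing the $y$-smooth part
$u_i\le y^{\ell^2}$ of each $m_i$, which is a restriction on $\mathcal S_i$,
and fixing $x$ modulo $u_1\cdots u_d$. The factors $\phi_{i,p}(x)$ with
$p\le y$ then become constant. The number of sums and the new modulus are both
$y^{O(\ell^2)}$.

\begin{lemma}\label{D}
Let $E=D_1\cap D_2$ and let $C$ be a large constant. Let $\eta\le1/\LL$ and
$P\le z$, with $\log P/\log(1/\eta)\to\infty$. Let $\mathcal X'$ be a class of
modulus $q\le1/\eta$ inside $a\bmod W$. For $r\le CB/P$ let $F_r(s,p)$ be
bounded by $1$ and supported on $[CB]\times(P,2P]$. Let $G_r(x)$ be a product
of functions bounded by $1$, namely one function of each $L_i(x)$, and one
function of $x$ modulo $E'$ for each flat $E'\ne E$. Suppose that
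\[
\Big|\sum_r\sum_{x\in\mathcal X',\ r\mid m_2}
\Upsilon(x/B)F_r(m_1,m_2/r)G_r(x)\Big|\ge\eta B^{n+1}.
\]
Then there are $J=O(1)$ non-zero pairs $(\sigma_j,\sigma_j')\in\Z^2$ and a
probability measure on $h\in\Z^J$ such that
\begin{equation}\label{diff}
\Big|\sum_{r\le CB/P}\sum_{s,p}\E_h1_{h\ \rm generic}\prod_\omega
\mathcal C^{|\omega|}F_r(s+c_\omega r,\,p_\omega)\Big|\ge\eta^{O(1)}B^2 .
\end{equation}
Here $c_\omega=\sum_j\omega_jh_j\sigma_j$ and
$p_\omega-p=\sum_j\omega_jh_j\sigma'_j$ are both $o(P)$. We call $h$ generic
if none of these linear forms in $h$ vanishes at $h$, apart from those that
vanish identically.
\end{lemma}
\begin{proof}
Each factor of $G_r$ is invariant under a fixed integer vector $v_j\notin E$.
Put $(\sigma_j,\sigma'_j)=(m_1(qv_j),m_2(qv_j))$. Only $r\asymp B/P$
contribute. For each such $r$ apply Lemma \ref{cs}, with the vectors $qrv_j$
and $H=\eta^3P$. These vectors preserve the conditions of summation, and the
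variation of $\Upsilon$ costs $O(\eta^2B^{n+1})$ in total.

Each pair $(m_1,m_2)$ comes from $O(B^{n-1})$ vectors $x$. Apply H\"older's
inequality, and extend the sum to all $r\le CB/P$ and all $s,p$ by positivity.
Translating $(s,p)$ and putting $h=h^1-h^0$ gives \eqref{diff} without the
genericity condition. That condition fails with probability $O(1/H)$.
\end{proof}

\begin{lemma}\label{B}
Suppose that $\phi_{i,p}$ is a Kummer function \eqref{kummer} whenever $p>y_1$
divides an element of $\mathcal S_i$. Let $E\subset D_1$ be a flat. Suppose
that every $m\in\mathcal S_1$ has either
\begin{enumerate}
\item a prime factor $q_1>y_2$ such that $\chi_{1,E,q_1}$ has order at least
$3$, or
\item prime factors $q_1,q_2>y_2$ such that $\chi_{1,E,q_1}$ has order $2$ and
$\chi_{1,E,q_2}$ has order $1$.
\end{enumerate}
If $C_0$ is large enough, then $S\ll e^{-\ell^3}B^{n+1}$.
\end{lemma}
\begin{proof}
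Suppose that $|S|\ge e^{-\ell^3}B^{n+1}$. We may assume $E=D_1\cap D_2$. Below,
$\eta$ denotes quantities of the form $e^{-O(\ell^6)}$.

\emph{Differencing.} Freeze the primes up to $y_1$. For each flat $E'$, the
product of the characters attached to $E'$ is a function of $x$ modulo $E'$.
For $E\subset D_i$ write $\chi_{i,m}=\prod_{p\mid m,\,p>y_1}\chi_{i,E,p}$, and
interpret this as zero when it is undefined. Put $s=m_1$ and $t=m_2$. Every
other $i$ with $E\subset D_i$ has $m_i=\alpha_is+\beta_it$, where $\alpha_i$
and $\beta_i$ are units at all $p>w$. Up to functions of a single $m_i$, the
factor attached to $E$ is therefore
\[
\chi_{2,t}(s)\,\chi_{1,s}(t)\prod_{i\ge3,\ E\subset D_i}\chi_{i,m_i}(t).
\]
Write $t=pr$, where $p$ is the least prime factor of $t$ in
$(e^{\ell^7},e^{\ell^8}]$, and restrict $p$ to a dyadic range $(P,2P]$. For
fixed $r$, the choice of $p$ is a condition on $t$. So Lemma \ref{D} applies
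with
\[
F_r(s,p)=1_{\mathcal S_1}(s)\,\chi_{2,p}(s)\,\chi_{1,s}(p)
\prod_{i\ge3,\ E\subset D_i}\chi_{i,\alpha_is+\beta_ipr}(p)
\]
for $s\le CB$ and primes $p\in(P,2P]$.

Fix $\pi=(p,h)$, with $h$ generic and all $p_\omega$ prime. Each factor in
\eqref{diff} is a function of $s+cr$, for a rational $c\ll P$ of bounded
denominator. For $i\ge3$ we have $c=c_\omega+\beta_ip_\omega/\alpha_i\neq0$.
The factors with $c=0$ multiply to
$1_{\mathcal S_1}(s)\psi_\pi(s)\chi_{1,s}(\zeta_\pi)$. Here $\psi_\pi$ is a
Dirichlet character of modulus $P^{O(1)}$, and
\[
\zeta_\pi=\prod_{\omega:\,c_\omega=0}p_\omega^{(-1)^{|\omega|}} .
\]
If $c_\omega=0$ and $\omega\ne0$, then $p_\omega\neq p$ by genericity. Hence
$v_p(\zeta_\pi)=1$. Let $D_\pi(s)$ be the average over $r$ of the product of
the factors with $c\ne0$. Put $D_\pi=0$ for all other $\pi$, and let $p$ be
uniform among the integers in $(P,2P]$. Then
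\begin{equation}\label{beforecs}
\sum_{s\in\mathcal S_1\cap[CB]}
\big|\E_\pi\psi_\pi(s)\chi_{1,s}(\zeta_\pi)D_\pi(s)\big|^2\ge\eta B .
\end{equation}

\emph{A type II sum.} Restrict to one of the two cases, and write $s=mq_1$ or
$s=mq_1q_2$. Fix the order $e$ of $\chi_{1,E,q_1}$, and fix dyadic ranges for
$m$ and the $q_j$. Admissibility gives $m>Q$. Let $k=\Q(\mu_e)$. The character
$\chi_{1,E,q_1}$ is the $e$-th power residue symbol at a prime
$\mathfrak q\mid q_1$ of $k$ of degree one. By positivity we may let $m$,
$\mathfrak q$ and $q_2$ vary independently in \eqref{beforecs}. We let
$\mathfrak q$ run over all primes of degree one with norm in its range, and
$q_2$ over all primes in its range.

Let $\mathfrak f$ be the exceptional conductor in Lemma \ref{pnt} for $k$ and
$Y=\exp(\frac12\sqrt{\log y_2})$, if there is one. Expand the square. The pairs
$(\pi,\pi')$ such that $p$ divides $\mathrm N\mathfrak f$ or occurs in
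$\zeta_{\pi'}$ have probability $\ell^{O(1)}/P$. Choose a pair outside this
set, and put
\[
\psi=\psi_\pi\overline{\psi_{\pi'}},\qquad
\kappa(\mathfrak q)=\leg{\zeta_\pi/\zeta_{\pi'}}{\mathfrak q}_e .
\]
For a suitable pair we get
$|\sum_s(\alpha*\beta)(s)D_\pi(s)\overline{D_{\pi'}(s)}|\ge\eta B$. Here
$\alpha(m)$ is bounded by $1$, and in the two cases
\[
\beta(u)=\psi(u)\sum_{\mathrm N\mathfrak q=u}\kappa(\mathfrak q)
\qquad\text{or}\qquad
\beta(u)=\psi(u)\sum_{q_1q_2=u}\kappa(q_1).
\]
In particular $\beta\ll1$ and $\alpha*\beta\ll\LL^2$.

Open the averages $D_\pi$ and $D_{\pi'}$. Apply the second part of Lemma
\ref{cs} in the variables $(s,r,r')$, with $H=B/P^2$. All slopes $c$ are
non-zero, so $\alpha*\beta$ has a Gowers norm at least $P^{-O(1)}$. By Lemma
\ref{typeII}, its sum over some progression of modulus at most $K$ has modulus
at least $B/K$. Here $K=\exp(\ell^{C_1})$, and $C_1$ does not depend on $C_0$.
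We take $C_0=2C_1+20$, which excludes the other alternative in that lemma.

\emph{The contradiction.} Fix $m$ and expand the progression in Dirichlet
characters. This replaces $\psi$ by characters $\psi'$ of modulus at most
$KP^{O(1)}$. Since $v_p(\zeta_\pi/\zeta_{\pi'})=1$, the character $\kappa$ has
order $e$ on the inertia groups above $p$.

In case (1), put $\Psi=\kappa\cdot(\psi'\circ\mathrm N)$. We have
$\kappa(\bar{\mathfrak a})=\overline{\kappa(\mathfrak a)}$, and so
$\Psi(\mathfrak a)\overline{\Psi(\bar{\mathfrak a})}=\kappa(\mathfrak a)^2$.
As $e\ge3$, it follows that $\Psi$ is ramified above $p$. In case (2), one of
$\kappa\psi'$ and $\psi'$ is ramified at $p$, and we fix the prime that carries
the other one. In both cases we are summing, over the primes in an interval, a
character that is neither principal nor exceptional. Lemma \ref{pnt} saves a
factor $e^{-c\sqrt{\log y_2}}=o(1/K)$. This is a contradiction.
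\end{proof}

\begin{lemma}\label{C}
Suppose that $\phi_{i,p}$ is a Kummer function whenever $p>y_2$ divides an
element of $\mathcal S_i$. Suppose that for these $p$ the order of
$\chi_{i,E,p}$ is $1$ or $2$ and depends only on $(i,E)$. If for some flat $E$
this order is $2$ for an odd number of indices $i$, then
$S\ll e^{-\ell^3}B^{n+1}$.
\end{lemma}
\begin{proof}
Suppose that $|S|\ge e^{-\ell^3}B^{n+1}$, and freeze the primes up to $y_2$.
We may assume $E=D_1\cap D_2$. Consider the Jacobi symbols $(\frac{m_j}{m_i})$
with $i\ne j$ and $E\subset D_i\cap D_j$. They all agree up to constant signs.
This follows from quadratic reciprocity and the linear relations between the
$m_i$, since the class $a$ is fine. So the factor attached to $E$ is a constant
multiple of $(\frac{m_1}{m_2})$.

Write $m_2=pr$, where $p$ is the least prime factor of $m_2$ in $(Q,z]$, and
restrict $p$ to a dyadic range $(P,2P]$. Apply Lemma \ref{D} with
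$\eta=\exp(-\ell^{O(1)})$ and $F_r(s,p)=(\frac sp)$, for $s\le CB$ and primes
$p\in(P,2P]$. In \eqref{diff} the variable $s$ runs over an interval, and the
summand $\prod_\omega(\frac{s+c_\omega r}{p_\omega})$ has period
$P^{O(1)}=B^{o(1)}$. If $\omega\neq0$ and $p_\omega=p$, then $0<|c_\omega|<p$
by genericity. So when $p\nmid r$, the part of the summand modulo $p$ is the
Legendre symbol of a polynomial with a simple root at $0$. By Weil's bound the
left side of \eqref{diff} is $O(B^2P^{-1/2})$. This contradicts $P\gg Q$.
\end{proof}

\begin{lemma}\label{reduction}
For every $n\ge1$ we have
$T(B)=\sum_{\ee\in\mathcal G}T_\ee+o(B^{n+1}\LL^{-\Delta})$, where
\[
T_\ee=\sum_{x\equiv a\bmod W}\Upsilon(x/B)\mathfrak z(x)
\prod_i1_{\rm adm}(m_i)
\prod_{\substack{p\mid m_i\\p\le y_2}}\theta_{i,p}(x)
\prod_{\substack{p\mid m_i\\p>y_2}}\gamma_{i,R_i}(p)\leg{R_i(x)}p .
\]
\end{lemma}
\begin{proof}
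If $n=1$, then $G_i^0$ is trivial and this is \eqref{start}. Let $n\ge2$. In
\eqref{start}, expand every $\theta_{i,p}$ with $p>y_1$ by Lemma \ref{expand}
and multiply out. Call a resulting term \emph{regular} if at the primes
$p>y_2$ it uses only real Kummer functions, and the pairs $(i,E)$ at which the
order is $2$ do not depend on $p$ and form a pattern. The regular terms add up
to $\sum_\ee T_\ee$.

To bound the other terms, choose for each $(i,p)$ one of the $O(1)$ terms of
the expansion, uniformly and independently. Multiply its coefficient by the
number of choices. The full expansion is the expectation over these choices.
For a fixed choice, the coefficients give functions $a_i(m_i)$ bounded by
$e^{O(\ell^2)}$.

For each $i$, sort the admissible integers into $O(1)$ sets. Record whether
$\theta^\perp$ occurs in $(y_1,y_2]$, whether it occurs above $y_2$, and which
orders occur above $y_2$ at each flat. The irregular terms correspond to
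certain products $\mathcal S_1\times\dots\times\mathcal S_d$ of these sets.
Replace $\mathfrak z$ by residue classes, using Lemma \ref{ekedahl} with
$Y=\exp(\ell^{5/2})$. We obtain $e^{O(\ell^{5/2})}$ sums \eqref{S}. If
$\theta^\perp$ occurs, use Lemma \ref{A}. If it does not, and the orders at
some $(i,E)$ are neither all $1$ nor all $2$, use Lemma \ref{B}. In the
remaining case each $i$ has an even number of flats of order $2$, by
\eqref{kummer}. Irregularity then means that Lemma \ref{C} applies.
\end{proof}

\section{Evaluating the main term}
For $b$ as in Definition \ref{defB}, not necessarily in $\mathcal B$, put
$\epsilon_b=b_\infty(x)\prod_{p\le w}b_p(x)$. This is constant for
$x\equiv a\bmod W$ with $\Upsilon(x/B)\ne0$. By \eqref{volume}, the product
\[
\mathfrak S_w=\prod_{p\le w}\Big(1-\frac1p\Big)^{-\Delta}
\prod_{p>w}\Big(1-\frac1p\Big)^{-\Delta}\vol\Omega_p^\circ
\]
converges to a positive number.

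\begin{lemma}\label{cell}
We have
\[
T(B)=\Big(\frac{\mathfrak S_w}{W^{n+1}\prod_i\Gamma(\delta_i)}
\Big(\sum_{b\in\mathcal B}\epsilon_b\Big)\int\Upsilon+o(1)\Big)
\frac{B^{n+1}}{\LL^\Delta}.
\]
\end{lemma}
\begin{proof}
Fix $\ee\in\mathcal G$. On the support of $T_\ee$ the $m_i$ are square-free and
pairwise coprime. Hilbert reciprocity therefore gives
$\prod_i(\frac{R_i(x)}{m_i})=\epsilon_{(\ee,1,\dots,1)}$. Write $m_i=t_ir_i$,
where $t_i$ is the $z$-smooth part. Let $\gamma_i$ and $\gamma_i^*$ be the
functions of Lemma \ref{model} for $(i,R_i)$. Put
\[
\widetilde\theta_{i,p}(x)=\theta_{i,p}(x)\leg{R_i(x)}p\quad(p\le y_2),\qquad
\widetilde\theta_{i,p}(x)=\gamma_{i,R_i}(p)\quad(y_2<p\le z).
\]
Call an error negligible if it is $O_A(B^{n+1}\LL^{-A})$ for every $A$. If
$t_i$ is admissible and $m_i$ is not, then $m_i$ has more than $\ell^2$ prime
factors or is divisible by the square of a prime $p>z$. Hence, up to a
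negligible error,
\begin{equation}\label{Te}
T_\ee=\epsilon_{(\ee,1,\dots,1)}\sum_{x\equiv a\bmod W}\Upsilon(x/B)
\mathfrak z(x)\prod_i1_{\rm adm}(t_i)\,\gamma_i(r_i)
\prod_{p\mid t_i}\widetilde\theta_{i,p}(x).
\end{equation}
Note that $t_i\le z^{\ell^2}=B^{o(1)}$.

\emph{Passing to the model.} We replace each $\gamma_i$ in turn by
$\gamma_i^*$. Suppose that doing so for $i=1$, say, changes \eqref{Te} by at
least $B^{n+1}\LL^{-A}$. Replace $\mathfrak z$ by residue classes using Lemma
\ref{ekedahl}, and freeze the primes up to $y_2$. The summand is now
$\Upsilon(x/B)$ times a product of functions of the individual $m_i$, each of
size $O(\LL)$. The first of these is
$(\alpha*(\gamma_1-\gamma_1^*))(m_1/u_1)$. Here $|\alpha|\le1$, and $\alpha$ is
supported on $z$-smooth integers between $Q$ and $B^{o(1)}$.

Split both factors into dyadic ranges. Apply the second part of Lemma \ref{cs},
with multiples of vectors in $D_j\setminus D_1$, and then Lemma \ref{typeII}.
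All losses are $\exp(\ell^{O(1)})=Q^{o(1)}$. So $\gamma_1-\gamma_1^*$ has a sum
of size at least $XQ^{-o(1)}$ on a progression of modulus $Q^{o(1)}$ in some
interval $[X,2X]$ with $X=B^{1+o(1)}$. This contradicts Lemma \ref{model}(3).
Hence the replacements cost a negligible error. By Lemma \ref{ekedahl} we may
then drop from $\mathfrak z$ the conditions at primes $p>z$.

\emph{Summing the model.} Expand $\gamma_i^*$ over the characters $\chi_i$, and
fix pairwise coprime admissible $t_1,\dots,t_d$. The summand is then
$\Pi^{-d}\Upsilon(x/B)\prod_i\rho_{\chi_i}(m_i/t_i)$ times a product of local
factors at the primes $p\le z$. Apply the fundamental lemma on cubes of side
$B/Q$, in classes modulo the product of $W$, the $t_i^2$ and the conductors of
the $\chi_i$. By Lemma \ref{model}(2), the sum over $x$ is
\begin{equation}\label{sieved}
\Pi^{-d}B^{n+1}\int\Upsilon(x)\prod_i\rho_{\chi_i}\big(Bm_i(x)/t_i\big)\,dx\
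\prod_{p\le z}(\text{mean of the factor at }p),
\end{equation}
with an error $O(B^{n+1}\LL^{O(1)}/(Qt_1\cdots t_d))$. The sum of these errors
is negligible.

Suppose first that some $\chi_i$ is exceptional, with conductor $q^*$. It has
bounded order, so $q^*$ is a bounded multiple of a square-free number coprime
to $W$. Let $p>w$ divide $q^*$. If $p\mid t_1\cdots t_d$, the mean at $p$ is
$O(1/p)$. Otherwise it is, up to $O(p^{-2})$, the mean of a product of
characters of the $L_j(x)$, of which the $i$-th is non-principal. This is
$O(p^{-1/2})$, by Weil's bound on parallel lines. So the sum of \eqref{sieved}
over the $t_j$ is $O(B^{n+1}\LL^{O(1)}(q^*)^{-1/3})$, which is negligible.

Now let $\chi_i=\xi_i\in\Xi_i$ for all $i$, and put
$b=(\ee,\xi_1,\dots,\xi_d)$. We have
$\overline{\xi_i}(r_i)=\overline{\xi_i}(m_i)\xi_i(t_i)$. By the product formula,
$\epsilon_{(\ee,1,\dots,1)}\prod_i\overline{\xi_i}(m_i)=\epsilon_b$. The weight
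at a prime $p\mid t_i$ becomes $\xi_i(p)\widetilde\theta_{i,p}(x)$. Its modulus
is at most $\theta_{i,p}(x)$ for $p\le y_2$, and at most $\gamma_{i,1}(p)$ for
$p>y_2$. If $b\in\mathcal B$, it equals these non-negative weights.

For the non-negative weights, let $\nu_{p,i}$ be the mean at $p$ when
$p\mid t_i$. Let $\nu_{p,0}$ be the mean when $p\nmid t_1\cdots t_d$, and put
$\nu_p=\sum_{i=0}^d\nu_{p,i}$. Then $\nu_p=\vol\Omega_p^\circ$ for $p\le y_2$,
and $\nu_p=\vol\Omega_p^\circ+O(p^{-3/2})$ for $p>y_2$. Also
$\nu_{p,i}=\gamma_{i,1}(p)/p+O(p^{-3/2})$ for $i\ge1$. Assign the primes
$w<p\le z$ independently to the $t_i$, with probabilities $\nu_{p,i}/\nu_p$.
The expected number of prime factors of $t_i$ is $O(\ell)$. In each of the four
intervals it tends to infinity, because $\delta_i>0$. So all $t_i$ are
admissible with probability $1-o(1)$. The sum over admissible $t_i$ of the
product of the local means is therefore
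\[
(1+o(1))W^{-n-1}\prod_{w<p\le z}\nu_p
=(1+o(1))W^{-n-1}\mathfrak S_w\Pi^{\Delta}.
\]
Finally, Lemma \ref{model}(4) gives
\[
\Pi^{-d}\prod_i\rho_{\xi_i}\big(Bm_i(x)/t_i\big)
=\frac{1_{b\in\mathcal B}+o(1)}{\prod_i\Gamma(\delta_i)}\,(\Pi\LL)^{-\Delta}.
\]
Insert the last two formulas into \eqref{sieved}, sum over $b$, and use Lemma
\ref{reduction}.
\end{proof}

\subsection*{Proof of Theorem \ref{main}}
\begin{proof}
The number $2N_f(B)$ counts the $x\in\Z^{n+1}$ with $x/B\in\Omega_\infty$ and
$x\in\Omega_p$ for all $p$. Let $2N_{f,w}(B)$ count those that also lie in
$\Omega_p^\circ$ for all $p>w$. Every other $x$ violates \eqref{transversal}
at some $p>w$. The primes $p>\LL^{d+2}$ account for $O(B^{n+1}\LL^{-d-1})$
vectors, by Lemma \ref{ekedahl} and a direct count of the $x$ with
$p^2\mid L_i(x)$. For the smaller primes we use \eqref{upper} with $q=p^2$.
This gives
\begin{equation}\label{tail}
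\limsup_{B\to\infty}\frac{N_f(B)-N_{f,w}(B)}{B^{n+1}\LL^{-\Delta}}
\ll\sum_{p>w}\frac1{p^2}\ll\frac1w,
\end{equation}
with an implied constant independent of $w$.

Fix $w$. The sets $\Omega_\infty$ and $\Omega_p$ are semi-algebraic, so their
boundaries have measure zero. The same is true of the $D_i$. Hence the
indicator of $\Omega_\infty\times\prod_{p\le w}\Omega_p$ agrees with a finite
sum of functions $\Upsilon\cdot1_{a\bmod W}$, of the kind considered above,
outside a finite union of products of cubes and residue classes. This union can
be given arbitrarily small measure, with the sum bounded by $1$ on it. Its
contribution is controlled by \eqref{upper}. Lemma \ref{cell} now gives
\[
N_{f,w}(B)=(c_{f,w}+o(1))B^{n+1}\LL^{-\Delta},
\]
where $c_{f,w}$ is \eqref{constant} with $\Omega_p$ replaced by
$\Omega_p^\circ$ for $p>w$. By \eqref{volume} we have $c_{f,w}\to c_f$ as
$w\to\infty$. Together with \eqref{tail}, this proves the asymptotic formula.

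It remains to prove positivity. Let $a$ be a primitive integer vector whose
fibre is everywhere locally soluble, with $f$ smooth along that fibre. Then $f$
is smooth with geometrically integral fibres over a Zariski neighbourhood of
$a$. So $a$ lies on no divisor with $\delta_D<1$. As $c_f$ is determined by
$N_f$, we may choose the $D_i$ so that none of them contains $a$.

Take $w\ge w_0$ larger than every prime factor of $\prod_iL_i(a)$. Take $W$
sufficiently divisible, and take $\Upsilon\neq0$ supported in a sufficiently
small neighbourhood of a positive multiple of $a$ in the open unit cube. By the
implicit function theorem, every vector counted by $T(B)$ is then counted by
$2N_f(B)$. For all $b\in\mathcal B$ and $p>w$ we have $b_p(a)=1$, so the
product formula gives $\epsilon_b=1$. The set $\mathcal B$ contains the
trivial element. Lemma \ref{cell} thus gives $T(B)\gg B^{n+1}\LL^{-\Delta}$,
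and hence $c_f>0$.
\end{proof}

\end{document}
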